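# The Sign of the Determinant of Random Symmetric Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A_n$ be a symmetric $n\times n$ matrix whose entries on and above the diagonal are i.i.d. and subgaussian with mean $0$ and variance $1$, for example uniform signs. We prove that
$$\mathrm P[\det A_n>0]=\frac12+\frac12\sqrt{\frac{e}{\pi n}}\,\cos\frac{\pi n}2+O(n^{-3/5+\varepsilon}).$$
We also prove a local limit theorem for the number of eigenvalues below any bulk energy. The proof extrapolates from matrices with a large Gaussian component to matrices with a tiny one. The tiny component is then removed by exposing a few entries a second time.

## 1 Introduction and Results

Let $\nu$ be a fixed subgaussian distribution on $\mathbb R$ with mean $0$ and variance $1$. Let $A_n$ be the symmetric $n\times n$ matrix whose entries on and above the diagonal are independent with law $\nu$, and put $H=n^{-1/2}A_n$.

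For a real symmetric matrix $M$, we write $\mathcal N(M,E)$ for the number of eigenvalues smaller than $E$. The *index* of $M$ is $\operatorname{ind}M=\mathcal N(M,0)$. We denote the semicircle density by $\rho_{sc}(x)=(2\pi)^{-1}\sqrt{(4-x^2)_+}$ and its distribution function by $F$.

The size of $\det A_n$ is well understood. It vanishes with exponentially small probability [8], and $\log|\det A_n|$ is asymptotically normal [7, 24]. This paper determines the distribution of its sign.

**The sign of the determinant.** If all $n^2$ entries of a matrix are i.i.d., then exchanging two rows shows that both signs are equally likely. No such symmetry is available for a symmetric matrix of even order, even if $\nu$ is uniform on $\{-1,1\}$. To our knowledge, it was not known in this case whether $\mathrm P[\det A_n>0]$ tends to $1/2$. Our main result shows that it does, and identifies the bias.

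**Theorem 1.** *For every $\varepsilon>0$,*
$$\mathrm E[\operatorname{sgn}\det A_n]=\sqrt{\frac{e}{\pi n}}\,\cos\frac{\pi n}{2}+O(n^{-3/5+\varepsilon}).$$
*In particular, the number of symmetric $n\times n$ matrices with entries $\pm1$ and positive determinant is*
$$2^{n(n+1)/2-1}\left(1+\sqrt{\frac e{\pi n}}\cos\frac{\pi n}2+O(n^{-3/5+\varepsilon})\right).$$

The leading term does not depend on $\nu$. The numbers in the second assertion have been tabulated for small $n$ [21].

**A local limit theorem for the index.** The sign of a nonzero determinant is $(-1)^{\operatorname{ind}H}$. For $E\in(-2,2)$, the variable $\mathcal N(H,E)-nF(E)$ is asymptotically normal with variance
$$\sigma^2=\pi^{-2}\log n,$$
see [7, 18]. This gives no information on individual values of $\mathcal N(H,E)$, or on its parity. Our second result does.

**Theorem 2.** *Uniformly for $k\in\mathbb Z$ and for $E$ in a compact subset of $(-2,2)$,*
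$$\mathrm P[\mathcal N(H,E)=k]=\frac1{\sqrt{2\pi}\,\sigma}\exp\left(-\frac{(k-nF(E))^2}{2\sigma^2}\right)+o(1/\sigma).$$

Consequently, the index is asymptotically uniform modulo every fixed integer.

**Related work.** Costello, Tao and Vu [10] proved that random symmetric Bernoulli matrices are invertible with probability $1-o(1)$. Campos, Jenssen, Michelen and Sahasrabudhe [8] obtained an exponential bound for every subgaussian $\nu$. A recent preprint [22] treats the sharp exponential rate for signs.

The central limit theorem for the counting function is due to Gustavsson [16] for the unitary Gaussian ensemble and to O'Rourke [23] for the orthogonal one (GOE). Bourgade and Mody [7] and Landon and Sosoe [18] extended it to general entries.

Finer results were obtained in exactly solvable cases. Delannay and Le Caër [11] studied the law of the GOE determinant. Majumdar, Nadal, Scardicchio and Vivo [20] studied the index of Gaussian matrices. Forrester and Lebowitz [15] proved local limit theorems for determinantal processes and some related ensembles.

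For general entries, the closest results are fixed energy universality [5] and the comparison theorems for single eigenvalues in [17]. Their error terms are $o(1)$ or a small negative power of $n$. Zhang [25] proved universality of gaps with error $n^{-1/2+\varepsilon}$ when the entries take sufficiently many values. Theorem 1 requires an error $o(n^{-1/2})$, for a discontinuous statistic and for entries that may take only two values.

**Techniques and outline.** We embed $H$ in a family $H_t$ with a Gaussian component of variance $t$, and argue in three steps.

* For $t$ a small negative power of $n$, we compare $H_t$ with the GOE. We use the coupling and deconvolution scheme of Bourgade, Erdős, Yau and Yin [5] with the optimal estimate of Bourgade [4]. The linear statistic that arises is treated by Stein's method, following Landon and Sosoe [19]. We include this computation because their assumptions on the diagonal differ from ours.
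* We pass from such $t$ down to $t$ slightly above $n^{-2}$. On each of a bounded number of overlapping ranges, the law of $\mathcal N(H_t,E)$ is very nearly a polynomial in $t$ of bounded degree, so it can be extrapolated. This step replaces the reverse heat flow of [12], which needs smooth entries. Polynomial approximation in a small parameter also appears, for a different purpose, in [9].
* We remove the remaining Gaussian component. Here we expose about $n^{1/5}$ entries again. Their effect on the relevant eigenvalue is essentially a sum of independent variables, which hides the Gaussian component. Smoothing by a further round of exposure was used for random hypergraphs by Behrisch, Coja-Oghlan and Kang [2]. The arithmetic input comes from [8].

The last two steps are the new ones. Section 2 lists the results that we quote. Section 3 reduces both theorems to four propositions, which are proved in Sections 4–7.

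## 2 Preliminaries

We fix a sufficiently small $\kappa>0$, put $\varphi=n^{\kappa/100}$, and assume that $n$ is large. The energy $E$ lies in a fixed compact subset of $(-2,2)$, and $\rho=\rho_{sc}(E)$. Implied constants may depend on this subset, on $\nu$ and on $\kappa$. In exponents such as $n^{C\kappa}$, the constant $C$ is absolute.

A quantity is *negligible* if it is $O(n^{-A})$ for every $A$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. A *position* is a pair $i\le j$. We write $\hat g(\xi)=\int e^{i\xi a}g(a)\,da$, and similarly for measures.

A *Wigner matrix* is a real symmetric matrix $X$ with independent centred entries in all positions, off-diagonal variance $1/n$ and diagonal variance $\Theta(1/n)$, such that the $\sqrt nX_{ij}$ are uniformly subgaussian. The GOE matrix $G$ is the Gaussian Wigner matrix with diagonal variance $2/n$. The function $m(w)=\int\rho_{sc}(x)(x-w)^{-1}dx$ satisfies $m^2+wm+1=0$.

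**Theorem 3** ([14], [3]). *Let $X$ be a Wigner matrix and let $\varepsilon>0$. W.o.p. the following hold.*

1. *We have $\|X\|\le2+\varepsilon$ and $\sup_x|\mathcal N(X,x)-nF(x)|\le n^\varepsilon$. The unit eigenvectors satisfy $\|u\|_\infty\le n^{-1/2+\varepsilon}$.*
2. *Let $R=(X-w)^{-1}$, where $|\operatorname{Re}w|\le3$ and $\operatorname{Im}w\ge\eta$ for some $\eta\in[n^{-1/2},1]$. Then*
$$\max_{i,j}|R_{ij}-\delta_{ij}m(w)|+\Big|\frac1n\sum_{i,j}R_{ij}-m(w)\Big|\le n^\varepsilon(n\eta)^{-1/2}.$$

By integration by parts, part 1 gives
$$\Big|\operatorname{tr}g(X)-n\int g\rho_{sc}\Big|\le n^\varepsilon\|g'\|_{L^1}.\tag{1}$$

We call a real symmetric matrix $W$ *regular* if

* $\|W\|\le3$ and $\max|W_{ij}|\le\varphi/\sqrt n$,
* it has an orthonormal eigenbasis $(u_a)$ with $\|u_a\|_\infty^2\le\varphi/n$, and
* every interval of length $1/n$ contains at most $\varphi$ of its eigenvalues $\lambda_a$.

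A Wigner matrix multiplied by a factor $1+o(1)$ is regular w.o.p.

**Theorem 4** ([8, Theorem 1.1 and Sections 2.1 and 4]). *There is $c=c(\nu)>0$ such that, with probability $1-O(e^{-cn})$, the matrix $H$ is invertible and each of its unit eigenvectors $u$ satisfies*
$$\operatorname{dist}(\theta u,\mathbb Z^n)^2\ge c\min(\theta^2,n)\qquad\text{for all }|\theta|\le e^{cn}.\tag{2}$$

For $0<t<1/2$, define $z$ in the upper half-plane by
$$m(z)=\omega:=\sqrt{1-t}\;m(E+i0).$$
Then $\operatorname{Im}z=\Theta(t)$. Put
$$Z(X)=\frac1\pi\operatorname{Im}\Big[\operatorname{tr}\log(X-z)-n\int\log(x-z)\rho_{sc}(x)\,dx\Big].\tag{3}$$
By (1), $|Z(X)|\le n^\varepsilon$ w.o.p. for a Wigner matrix $X$.

Dyson Brownian motion, in its Ornstein–Uhlenbeck form, transforms the spectrum of $X$ in time $-\log(1-t)$ into a vector distributed as the spectrum of $\sqrt{1-t}X+\sqrt tG$.

**Theorem 5** ([4, Section 3]; see also [6]). *Fix $c,\varepsilon>0$ and let $n^{-1+c}\le t\le n^{-c}$. Let $X$ be a Wigner matrix with all variances $1/n$, and let $G'$ be an independent GOE matrix. Run Dyson Brownian motion for time $-\log(1-t)$ from the spectra of $X$ and $G'$, using the same independent Brownian motions. Let $(\lambda_k)$ and $(\mu_k)$ be the increasingly ordered outcomes. Then w.o.p., for all $|k-nF(E)|\le n^{1/3}$,*
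$$\big|n\rho(\lambda_k-\mu_k)-Z(X)+Z(G')\big|\le n^\varepsilon\,\frac{1+|k-nF(E)|}{nt}.$$

In [4] the correction is linearised in the initial eigenvalues and centred at the $k$th quantile. Rigidity and Taylor's formula give the form above. Applying the theorem twice and subtracting shows that it also holds when $X$ is a GOE matrix.

**Theorem 6** ([23], [13]). *Let $\lambda_1<\dots<\lambda_n$ be the eigenvalues of $G$, and let $\gamma_k=F^{-1}(k/n)$. The following hold uniformly for $j/n$ and $k/n$ in a compact subset of $(0,1)$.*

1. *The variable $n\rho_{sc}(\gamma_k)(\lambda_k-\gamma_k)/\sigma$ is asymptotically standard normal.*
2. *The gaps $\Gamma_k=n\rho_{sc}(\gamma_k)(\lambda_{k+1}-\lambda_k)$ satisfy $\mathrm Eg(\Gamma_j)-\mathrm Eg(\Gamma_k)\to0$ for every smooth compactly supported $g$.*

Finally, we record a deterministic perturbation lemma. Let $W$ be regular and let $0<\delta\le1$. We write matrices in the eigenbasis of $W$ and set
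$$D=W-E,\qquad S=\{a:|\lambda_a-E|\le\delta/n\},\qquad T=S^c.$$
Regularity gives
$$|S|\le2\varphi,\qquad\sum_a\frac1{\max(|\lambda_a-E|,\delta/n)}\le\frac{\varphi^2n}\delta.\tag{4}$$

**Lemma 7.** *Let $P$ be a complex symmetric matrix whose entries outside $S\times S$ are at most $p\le\delta/(2\varphi^2n)$ in modulus. Put $M=D+P$. Then $M_{TT}^{-1}=|D_T|^{-1/2}Y|D_T|^{-1/2}$ with $\|Y\|\le2$. The entries of $B=P_{ST}M_{TT}^{-1}P_{TS}$ are at most $2p^2\varphi^2n/\delta\le p$ in modulus. If $P$ is real, then*
$$\mathcal N(W+P,E)=\mathcal N(W,E-\delta/n)+\operatorname{ind}(D_S+P_{SS}-B).\tag{5}$$

*Proof.* We have $M_{TT}=|D_T|^{1/2}(\operatorname{sgn}D_T+P')|D_T|^{1/2}$, where $\|P'\|_{HS}\le p\varphi^2n/\delta\le1/2$ by (4). This gives the formula for the inverse, and a second use of (4) gives the bound on $B$. If $P$ is real, then $M_{TT}$ has the same index as $D_T$. The index of $M$ is the sum of the indices of $M_{TT}$ and of its Schur complement, which is (5). ∎

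In particular, if $P$ is real and *all* its entries are at most $p\le1/(2\varphi^2n)$ in modulus, then taking $\delta=1$ gives
$$\mathcal N(W,E-4\varphi p)\le\mathcal N(W+P,E)\le\mathcal N(W,E+4\varphi p).\tag{6}$$

## 3 Proof of Theorems 1 and 2

### 3.1 Outline

Let $\nu'$ be a two-point distribution with mean $0$, variance $1/2$, and the same third moment as $\nu$. For $0\le t<1/2$ we generate a matrix $H_t$ in three rounds.

**R1.** Sample $H$.

**R2.** Mark each position independently with probability $2t$. Replace each marked entry by $n^{-1/2}$ times an independent sample from $\nu'$. Call the result $W_t$.

**R3.** Put $H_t=W_t+\sqrt t\,G$, with $G$ independent of $W_t$.

Thus $H_0=H$, and the first three moments of the off-diagonal entries of $H_t$ do not depend on $t$.

For a function $\Phi:\mathbb Z\to[-1,1]$, which may depend on $n$, write
$$\langle\Phi\rangle_t=\mathrm E\,\Phi(\mathcal N(H_t,E)),\qquad U(a)=\mathrm E\,\Phi\Big(\mathcal N\Big(G,E+\frac a{n\rho}\Big)\Big).$$
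All estimates below are uniform in $\Phi$. Set $t_*=n^{-2+3\kappa}$. The first proposition expresses $\langle\Phi\rangle_{t_*}$ through much larger values of $t$.

**Proposition 8.** *There are $O(1)$ times $t_j\in[n^{-5\kappa},n^{-4\kappa}]$ and real weights $b_j=O(1)$, independent of $\Phi$ and $E$, such that*
$$\langle\Phi\rangle_{t_*}=\sum_jb_j\langle\Phi\rangle_{t_j}+O(n^{-10}).$$
*Moreover, $\sum_jb_jQ(t_j)=Q(t_*)$ for every polynomial $Q$ of degree at most $1/\kappa$.*

The second proposition closes the gap between $t_*$ and $0$.

**Proposition 9.** *We have $\langle\Phi\rangle_0=\langle\Phi\rangle_{t_*}+O(n^{-3/5+8\kappa})$.*

At the times $t_j$ we can compare with the GOE.

**Proposition 10.** *Let $n^{-5\kappa}\le t\le n^{-4\kappa}$. There is a function $K$ with $\int K=1$ and $K(a)=O((1+|a|)^{-A})$ for every fixed $A$, such that*
$$\langle\Phi\rangle_t=\int U(-a)K(a)\,da+O(n^{-1+C\kappa}).$$
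*If $E=0$, then $\hat K(\pm\pi)=e^{(1-t)/2}+O(n^{-1/2})$.*

It remains to evaluate $U$. Let $\phi$ denote the standard normal density.

**Proposition 11.**

1. *If $E=0$ and $\Phi(k)=(-1)^k$, then for $|a|\le n^{1/4}$,*
$$U(a)=(\pi n)^{-1/2}\cos\big(\pi(a+n/2)\big)+O\big((1+a^2)n^{-3/2}\big).$$
2. *If $\Phi$ is the indicator of $\{k\}$, and $\bar k=k-nF(E)$ satisfies $|\bar k|\le n^{1/4}$, then $\sigma U(a)=\phi((a-\bar k)/\sigma)+o(1)$ uniformly in $a$ and $k$.*

### 3.2 Deduction of the theorems

*Proof of Theorem 1.* Take $E=0$ and $\Phi(k)=(-1)^k$. For $t\in[n^{-5\kappa},n^{-4\kappa}]$, Propositions 10 and 11 give
$$\langle\Phi\rangle_t=\frac{e^{i\pi n/2}\hat K(-\pi)+e^{-i\pi n/2}\hat K(\pi)}{2\sqrt{\pi n}}+O(n^{-1+C\kappa})=\frac{e^{(1-t)/2}}{\sqrt{\pi n}}\cos\frac{\pi n}2+O(n^{-1+C\kappa}).$$
By Taylor's formula and the last assertion of Proposition 8, $\sum_jb_je^{-t_j/2}=1+O(1/n)$. Propositions 8 and 9 therefore yield
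$$\langle\Phi\rangle_0=\sqrt{\frac e{\pi n}}\cos\frac{\pi n}2+O(n^{-3/5+8\kappa}+n^{-1+C\kappa}).$$
By Theorem 4, $\operatorname{sgn}\det A_n=\Phi(\mathcal N(H,0))$ except with exponentially small probability. Both assertions follow on choosing $\kappa$ small. ∎

*Proof of Theorem 2.* If $|\bar k|>n^{1/4}$, then the probability is negligible by Theorem 3, and so is the main term. Otherwise let $\Phi$ be the indicator of $\{k\}$. Since $\sigma\to\infty$, Propositions 10 and 11 give $\sigma\langle\Phi\rangle_{t_j}=\phi(\bar k/\sigma)+o(1)$ for every $j$. The weights $b_j$ are bounded and sum to $1$, so Propositions 8 and 9 complete the proof. ∎

## 4 Extrapolation in the Gaussian Component

### 4.1 Outline

We call a function $f$ on real symmetric matrices *$r$-analytic* if $|f|\le n^3$ and the following holds for each fixed $k$ and large $n$. Let $W$ be regular, and let $\Delta$ range over the symmetric matrices supported on $k$ given positions. Then there is a holomorphic function $\tilde f$ on the polydisc of radius $r$ in $\mathbb C^k$ such that $|\tilde f|\le n^3$ and $f(W+\Delta)-\tilde f(\Delta)$ is uniformly negligible for real $\Delta$ in the polydisc.

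For $\Delta$ in this polydisc,
$$|u_a^{\mathsf T}\Delta u_b|\le2kr\varphi/n.\tag{7}$$

Given $t_0\ge0$, put $X_t=W_t+\sqrt{t-t_0}\,G$ for $t\ge t_0$. Adding an independent copy of $\sqrt{t_0}\,G$ to $X_t$ produces a matrix distributed as $H_t$.

**Lemma 12.** *There is an integer $d=d(\kappa)\ge1/\kappa$ with the following property. Suppose that $n^{-1/2+\kappa}\le r\le1$ and $0\le2t_0\le t_1\le n^{-\kappa}r^4$. If $f$ is $r$-analytic, then on $[t_0,t_1]$ the function $t\mapsto\mathrm Ef(X_t)$ is within $O(n^{-10})$ of a polynomial of degree at most $d$.*

Consider Lagrange interpolation at $d+1$ equally spaced points $\tau_j$ spanning $[t_1/2,t_1]$. Under the assumptions of the lemma it gives
$$\mathrm Ef(X_t)=\sum_j\beta_j\,\mathrm Ef(X_{\tau_j})+O(n^{-10})\qquad(t_0\le t\le t_1).\tag{8}$$
The weights $\beta_j=O(1)$ depend only on $t/t_1$ and $d$, and they reproduce polynomials of degree at most $d$.

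**Lemma 13.** *Let $0<t_0\le n^{-1-\kappa}$ and $h=\sqrt{nt_0}$. Then $f(X)=\mathrm E\,\Phi(\mathcal N(X+\sqrt{t_0}G,E))$ is $h\varphi^{-3}$-analytic.*

*Proof of Proposition 8.* Given $t\in[t_*,n^{-5\kappa}]$, set
$$t_0=\min(t,n^{-1-\kappa}),\qquad t_1=n^\kappa t,\qquad r=\varphi^{-3}\sqrt{nt_0}.$$
Then $r\ge n^{-1/2+\kappa}$. For either value of $t_0$ we have $(nt_0)^2\ge n^{3\kappa}t$, and hence $t_1\le n^{-\kappa}r^4$.

By Lemma 13 and (8), $\langle\Phi\rangle_t$ is a bounded linear combination of values $\langle\Phi\rangle_\tau$ with $n^\kappa t/2\le\tau\le n^\kappa t$, up to $O(n^{-10})$. Start from $t_*$ and apply this rule to every time that is still below $n^{-5\kappa}$. The procedure stops after at most $3/\kappa$ generations, with all times in $[n^{-5\kappa},n^{-4\kappa}]$. Every step reproduces polynomials of degree at most $d$. ∎

### 4.2 Proof of Lemma 12

Let $\nu_t^e$ be the law of the entry of $X_t$ in position $e$, and let $\delta^e=\nu^e_t-\nu^e_{t_0}$. For fixed $j$ and $|y|\le\varphi/\sqrt n$, the integral $\int(x-y)^j\delta^e(dx)$ is a polynomial in $t$ of bounded degree, and
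$$\int(x-y)^j\,\delta^e(dx)=O\big(t_1(\varphi/\sqrt n)^j\big).\tag{9}$$
The integral vanishes for $j\le3$ if $e$ is off the diagonal, and for $j\le1$ if $e$ is on the diagonal.

For $s\in[0,1]$, let $W$ have independent entries with laws $\nu^e_{t_0}+s\delta^e$, and put $q(s)=\mathrm Ef(W)$. This matrix is regular w.o.p., uniformly in $s$ and $t$. We have $q(1)=\mathrm Ef(X_t)$ and
$$q^{(k)}(s)=\sum_{e_1,\dots,e_k\text{ distinct}}\mathrm E\int f(W+\Delta)\prod_{i=1}^k\delta^{e_i}(dx_i),$$
where $\Delta$ has the entry $x_i-W_{e_i}$ in position $e_i$.

Choose $k_0$ with $n^3(\varphi^4n^{-\kappa})^{k_0}\le n^{-10}$, and let $k\le k_0$. At negligible cost we may restrict to regular $W$ and to $|x_i|\le\varphi/\sqrt n$. The entries of $\Delta$ are then at most $2\varphi n^{-\kappa}r$.

Replace $f(W+\Delta)$ by the Taylor polynomial of $\tilde f$ of degree $L$. By Cauchy's estimates, its coefficients satisfy $|c_\alpha|\le n^3r^{-|\alpha|}$. The total error is $O(n^{2k_0+3}(2\varphi n^{-\kappa})^L)$, which is $O(n^{-10})$ for a large fixed $L$. The subgaussian tails allow us to drop the restriction on the $x_i$ again. Thus
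$$q^{(k)}(s)=\sum_{e_1,\dots,e_k}\mathrm E\Big[1_{W\text{ regular}}\sum_{|\alpha|\le L}c_\alpha\prod_{i=1}^k\int(x-W_{e_i})^{\alpha_i}\delta^{e_i}(dx)\Big]+O(n^{-10}).\tag{10}$$

For $s=0$, neither the law of $W$ nor the $c_\alpha$ depend on $t$. Hence $q^{(k)}(0)$ is within $O(n^{-10})$ of a polynomial in $t$ of bounded degree.

For general $s$, we bound (10) using (9). Each off-diagonal position contributes a factor $O(t_1\varphi^4r^{-4}n^{-2})$, and each diagonal position contributes $O(t_1\varphi^2r^{-2}n^{-1})$. Summing over the positions gives
$$q^{(k_0)}(s)=O\big(n^3(t_1\varphi^4r^{-4})^{k_0}+n^{-10}\big)=O(n^{-10}).$$
Taylor's formula for $q(1)$ around $s=0$ finishes the proof. ∎

### 4.3 Proof of Lemma 13

We work in the eigenbasis of a regular matrix $W$, which does not change the law of $G$. We use Lemma 7 with $\delta=1$ and $P=\Delta+\sqrt{t_0}G$. Note that $h\le\varphi^{-50}$.

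First expose the entries of $\sqrt{t_0}G$ outside $S\times S$. Let $\mathcal G$ be the event that all of them are at most $\varphi h/n$ in modulus. This event holds w.o.p. On $\mathcal G$, by (7), Lemma 7 applies with $p=2\varphi h/n$ throughout the polydisc of radius $r=h\varphi^{-3}$. The matrix $\Sigma(\Delta)=\Delta_{SS}-B$ is holomorphic there, does not depend on $G_{SS}$, and satisfies
$$\|\Sigma(\Delta)\|_{HS}\le2\varphi\,(2kh\varphi^{-2}+8\varphi^4h^2)/n\le h/n.$$

The unexposed block $\sqrt{t_0}G_{SS}$ has a density $\gamma(Y)$ proportional to $\exp(-n^2\operatorname{tr}Y^2/4h^2)$. Put
$$\tilde f(\Delta)=\mathrm E\Big[1_{\mathcal G}\int\Phi\big(\mathcal N(W,E-1/n)+\operatorname{ind}(D_S+Y)\big)\,\gamma(Y-\Sigma(\Delta))\,dY\Big].$$
This function is holomorphic, because $\gamma$ is entire. The inner integral has modulus at most $\exp(n^2\|\operatorname{Im}\Sigma\|_{HS}^2/4h^2)\le2$. For real $\Delta$, equation (5) shows that $|f(W+\Delta)-\tilde f(\Delta)|\le\mathrm P[\mathcal G^c]$. ∎

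## 5 Removing the Gaussian Component

### 5.1 Outline

Put $\ell=n^{1/5}$ and $q=\ell/n^2$. We generate $H$ and $H_{t_*}$ together as follows.

**R1'.** Sample a matrix $W$ with the law of $H$.

**R2'.** Independently, declare each position *refreshed* with probability $q$, *marked* with probability $2t_*$, and unchanged otherwise. To obtain $H$, resample the refreshed and the marked entries of $\sqrt nW$ from $\nu$. To obtain $H_{t_*}$, resample the refreshed entries from $\nu$ and the marked ones from $\nu'$, and add $\sqrt{t_*}G$ after dividing by $\sqrt n$.

Both matrices have the correct laws. The next lemma shows that at most one eigenvalue of $W$ matters, and that it rarely does.

**Lemma 14.**

1. *If $n^{-0.45}\le\delta\le1$, then $H$ has an eigenvalue within $\delta/n$ of $E$ with probability at most $n^{3\kappa}\delta$.*
2. *$H$ has two eigenvalues within $n^{-6/5}$ of $E$ with probability at most $n^{-3/5+3\kappa}$.*

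The two versions of R2' displace such an eigenvalue in almost the same way.

**Lemma 15.** *Condition on a regular $W$, and let $u$ be a vector of its eigenbasis that satisfies (2). Put*
$$Y=n^{3/2}u^{\mathsf T}(H-W)u,\qquad Y'=n^{3/2}u^{\mathsf T}(H_{t_*}-W)u.$$
*Then $Y'$ has a density bounded by $\varphi n^{-1/10}$, and*
$$\sup_x\big|\mathrm P[Y\le x]-\mathrm P[Y'\le x]\big|=O(\varphi n^{-1/5+3\kappa}).$$

*Proof of Proposition 9.* We may assume that $W$ is regular and satisfies (2). Let $P$ be either $H-W$ or $H_{t_*}-W$.

Given $W$, the variable $n^{3/2}u_a^{\mathsf T}Pu_b$ is a sum of independent terms, one for each position, plus possibly a Gaussian of variance $O(n^{3\kappa})$. The sum has mean
$$-(q+2t_*)n^{3/2}u_a^{\mathsf T}Wu_b=o(1)$$
and variance $O(\varphi^4\ell)$. W.o.p. its terms are at most $4\varphi^2$ in modulus. By truncation and Bernstein's inequality, w.o.p. all entries of $P$ in the eigenbasis are at most
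$$p=\varphi^3\sqrt\ell\,n^{-3/2}=\varphi^3n^{-7/5}.$$

Apply Lemma 7 with $\delta=n^{-1/5}$. By Lemma 14, $|S|\ge2$ with probability at most $n^{-3/5+3\kappa}$. If $S$ is empty, then $\mathcal N(H,E)=\mathcal N(H_{t_*},E)$. If $S=\{a\}$, then
$$\mathcal N(W+P,E)=\mathcal N(W,E-\delta/n)+1\{\lambda_a-E+u_a^{\mathsf T}Pu_a-B<0\},$$
where $n^{3/2}|B|\le2\varphi^8n^{-1/10}$.

If $|\lambda_a-E|>2p$, the indicator is the same for both choices of $P$. The event $|\lambda_a-E|\le2p$ has probability at most $n^{-2/5+4\kappa}$, by Lemma 14. On this event, Lemma 15 shows that the conditional means of the two indicators differ by
$$O\big(\varphi n^{-1/5+3\kappa}+\varphi^8n^{-1/10}\cdot\varphi n^{-1/10}\big)=O(n^{-1/5+4\kappa}).$$
Multiplying the last two bounds proves the proposition. ∎

### 5.2 Proof of Lemma 15

For $e=(i,j)$ put $c_e=(2-\delta_{ij})nu_iu_j$, so that $\sum_ec_e^2\le2n^2$. The characteristic function of $Y$ is
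$$\psi_Y(\xi)=\prod_e\Big(1-q-2t_*+\big(q\hat\nu(c_e\xi)+2t_*\hat\nu(c_e\xi)\big)e^{-i\xi c_e\sqrt nW_e}\Big).$$
To obtain $\psi_{Y'}$, replace $2t_*\hat\nu$ by $2t_*\hat\nu'$ and multiply by $\exp(-n^{3\kappa}\xi^2)$.

In both products, the factor at $e$ has modulus at most $1-q(1-|\hat\nu(c_e\xi)|)$, and this bound exceeds $1/2$. Since $\nu$ and $\nu'$ are centred, the two factors differ by $O(t_*c_e^2\xi^2)$. Telescoping gives
$$|\psi_{Y'}|\le e^{-n^{3\kappa}\xi^2}\Pi,\qquad|\psi_Y-\psi_{Y'}|=O(n^{3\kappa}\xi^2\Pi),\tag{11}$$
where $\Pi=\exp\big(-q\sum_e(1-|\hat\nu(c_e\xi)|)\big)$.

We next bound $\Pi$ for $|\xi|\le n$. Let $\zeta$ be the difference of two independent samples from $\nu$. Then
$$1-|\hat\nu(y)|\ge\tfrac12\mathrm E[1-\cos y\zeta]\ge4\,\mathrm E\operatorname{dist}(y\zeta/2\pi,\mathbb Z)^2.$$
With probability $\Omega(1)$, the value $|\zeta|$ lies in a fixed compact subinterval of $(0,\infty)$. Fix such a value.

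Since $\|u\|_\infty^2\le\varphi/n$, at least $3n/(4\varphi)$ indices $i$ satisfy $|u_i|\ge1/(2\sqrt n)$. For such an $i$, apply (2) with $\theta=nu_i\xi\zeta/\pi$. The $i$th coordinate contributes at most $\min(\theta^2\varphi/n,1)$ and can be omitted. We obtain
$$\sum_{j\ne i}\operatorname{dist}(\theta u_j,\mathbb Z)^2=\Omega(n\min(\xi^2,1)).$$
Summing over $i$ counts each position at most twice. Therefore
$$\Pi\le\exp\big(-\Omega(\ell\varphi^{-1}\min(\xi^2,1))\big)\qquad(|\xi|\le n).$$

By (11) and Fourier inversion, the density of $Y'$ is $O(\sqrt{\varphi/\ell})$. Esseen's inequality bounds the distance between the distribution functions by
$$O\Big(\int_{-n}^nn^{3\kappa}|\xi|\,\Pi\,d\xi+\frac1n\Big)=O(n^{3\kappa}\varphi/\ell).\qquad∎$$

### 5.3 Proof of Lemma 14

We first prove an estimate of Wegner–Minami type (cf. [1]). For $t\in[n^{-1-\kappa},n^{-4\kappa}]$, $j\in\{1,2\}$ and $\delta>0$, up to a negligible error,
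$$\mathrm P[H_t\text{ has }j\text{ eigenvalues within }\delta/n\text{ of }E]\le n^{2\kappa}\delta^{j(j+1)/2}.\tag{12}$$

We may assume that $\delta\le1/10$. Put $t_0=n^{-1-\kappa}$, $h=n^{-\kappa/2}$ and $\eta=\delta/n$. Write $H_t=W+P$ with $P=\sqrt{t_0}G$ independent of $W$, and condition on a regular $W$. Let $S$ index the eigenvalues of $W$ within $1/n$ of $E$, and let $M=H_t-E$. W.o.p. Lemma 7 applies with $p=\varphi h/n$. Together with (4), it gives
$$\|M_{TT}^{-1}\|\le2n,\qquad\|M_{TT}^{-1}P_{TS}\|=O(\varphi^{5/2}h)=o(1).$$

Suppose that the columns of the $n\times j$ matrix $V$ are orthonormal eigenvectors of $M$ with eigenvalues in $[-\eta,\eta]$. Every unit vector $v$ in their span satisfies
$$\|v_T\|=\|M_{TT}^{-1}((Mv)_T-P_{TS}v_S)\|\le2\delta+o(1),$$
so $\|v_S\|\ge1/2$. By the Cauchy–Binet formula, some $I\subset S$ with $|I|=j$ has $(\det V_I)^2=\Omega(\varphi^{-2})$. As $\|V_I\|\le1$, the least eigenvalue of $V_IV_I^{\mathsf T}$ is $\Omega(\varphi^{-2})$.

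Let $R=(M-i\eta)^{-1}$. Since $\operatorname{Im}R\ge VV^{\mathsf T}/(2\eta)$, we conclude that $\|(R_{II})^{-1}\|=O(\varphi^2\eta)$. By Schur's formula, $(R_{II})^{-1}$ is the sum of $\sqrt{t_0}G_{II}$ and a matrix independent of $G_{II}$. For a given $I$, the last bound therefore has probability $O((\varphi^2\delta/h)^{j(j+1)/2})$. A union bound over $I$ proves (12).

*Part 1.* Couple $H$ and $H_{t_*}$ by R1–R3. W.o.p. $H$ is regular and at most $2n^{3\kappa}$ positions are marked. Hence w.o.p. all entries of $H_{t_*}-H$ in the eigenbasis of $H$ are at most $n^{-3/2+4\kappa}$. By (6), up to a negligible error, the probability in question is at most
$$\mathrm E\,\mathcal N(H_{t_*},E+2\delta/n)-\mathrm E\,\mathcal N(H_{t_*},E-2\delta/n).$$
Apply Proposition 8 with $\Phi(k)=k/n$ for $0\le k\le n$. Since the weights do not depend on the energy, this difference is a bounded combination of the corresponding differences at the times $t_j$, up to $O(n^{-9})$. By regularity and (12), each of those is $O(\varphi n^{2\kappa}\delta)$.

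*Part 2.* Let $\delta=n^{-1/5}$ and $\eta=\delta/n$. Define
$$\Theta(X)=\eta^4(X-E-i\eta)^{-2}(X-E+i\eta)^{-2},\qquad f(X)=(\operatorname{tr}\Theta)^2-\operatorname{tr}\Theta^2.$$
For real symmetric $X$ we have $f(X)=\sum_{a\ne b}\theta_a\theta_b$, where $\theta_a=(1+(\lambda_a-E)^2/\eta^2)^{-2}$. Thus the probability in question is at most $8\,\mathrm Ef(H)$.

We claim that $f$ is $\delta\varphi^{-4}$-analytic. Let $W$ be regular and let $\Delta$ lie in the corresponding polydisc. By (4) and (7), the matrix $|W-E\mp i\eta|^{-1/2}\Delta|W-E\mp i\eta|^{-1/2}$ has norm $O(1/\varphi)$. Hence both resolvents of $W+\Delta$ exist and have norm at most $2/\eta$. The defining formula for $f$ is therefore holomorphic and $O(n^2)$ on the polydisc, as claimed.

Now (8), with $t_0=0$ and $t_1=n^{-9/10}$, gives
$$\mathrm Ef(H)=O\Big(\max_{t_1/2\le t\le t_1}\mathrm Ef(H_t)+n^{-10}\Big).$$
Let $d_2$ be the distance from $E$ to the second nearest eigenvalue of $H_t$. If $H_t$ is regular, then
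$$f(H_t)=O\big(\varphi^2\min(1,(\eta/d_2)^4)+\varphi^2\delta^4\big).$$
By (12),
$$\mathrm E\min(1,(\eta/d_2)^4)=\int_1^\infty4x^{-5}\,\mathrm P[d_2\le x\eta]\,dx=O(n^{2\kappa}\delta^3).$$
Thus $\mathrm Ef(H)=O(\varphi^2n^{2\kappa-3/5})$, which proves part 2. ∎

## 6 Comparison with the GOE via Stein's Method

### 6.1 Outline

By Theorem 5, the entry distribution affects the eigenvalues near $E$ only through the common shift $Z$ defined in (3). We need its characteristic function with an error well below $n^{-1/2}$.

Let $X$ be either $W_t/\sqrt{1-t}$ or $G$. Put $\iota=1$ in the first case and $\iota=0$ in the second. Let $s_k$ be the cumulants of $\sqrt nX_{12}$, and set
$$\mu=\frac1\pi\operatorname{Im}\Big[\frac12\log(1-\omega^2)+\frac{\iota\omega^2}2-\frac{s_4\omega^4}4\Big],$$
$$v=\frac1{\pi^2}\Big[\log\frac{|1-\omega^2|}{t}-\iota(\operatorname{Im}\omega)^2+\frac{s_4}2\big(\operatorname{Im}(\omega^2)\big)^2\Big].$$
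In particular, $\mu=O(1)$ and $v=\pi^{-2}\log(1/t)+O(1)$.

**Lemma 16.** *Let $\psi(\xi)=\mathrm Ee^{i\xi Z(X)}$.*

1. *If $n^{-5\kappa}\le t\le n^{-4\kappa}$ and $|\xi|\le2/t$, then*
$$\psi(\xi)=\exp\big(i\mu\xi-v\xi^2/2+n^{-1/2}Q(\xi)\big)+O(n^{-1+C\kappa}).$$
*Here $Q$ is a polynomial of degree at most $3$ with bounded coefficients and $Q(0)=0$. For the GOE, $Q=0$.*
2. *If $X=G$ and $t=n^{-\tau}$ for a fixed $\tau\in(0,1)$, then $Z(G)/\sigma$ is asymptotically centred normal with variance $\tau$.*

*Proof of Proposition 10.* Let $V(a)=\mathrm E\,\Phi(\mathcal N(H_t,E+a/n\rho))$. Fix a smooth even cutoff $\chi$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Define $J$ by $\hat J(\xi)=\chi(t\xi)$.

The trace of $G$ is Gaussian with variance $2$ and is independent of the traceless part of $G$. Hence each of $U$ and $V$ is the convolution of a bounded function with a Gaussian density of variance $2t\rho^2$. The Fourier transform of this density is $e^{-t\rho^2\xi^2}$, so $U-U*J$ and $V-V*J$ are uniformly negligible.

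Apply Theorem 5 to $X=W_t/\sqrt{1-t}$, and put $y_k=n\rho(\mu_k-E)-Z(G')$. The vector $(y_k)$ is independent of $X$, and its law does not depend on the law of $X$. Let $I=\{k:|k-nF(E)|\le4\varphi\}$. W.o.p.,
$$n\rho(\lambda_k-E)=y_k+Z(X)+O(n^{-1+6\kappa})\qquad(k\in I).\tag{13}$$
Define
$$u(a)=\mathrm E\,\Phi\big(\min I-1+\#\{k\in I:y_k<a\}\big).$$

By rigidity, w.o.p. only indices in $I$ affect the counting function for $|a|\le2\varphi$. Dropping the error in (13) changes it on a set of values $a$ of measure $O(n^{-1+7\kappa})$. Since $\|J\|_\infty=O(1/t)$ and $J$ decays rapidly, we obtain
$$V(a)=(u*p)(a)+O(n^{-1+C\kappa})\qquad(|a|\le\varphi),\tag{14}$$
where $p(a)=\mathrm EJ(a-Z(X))$ and $\hat p(\xi)=\chi(t\xi)\psi(\xi)$.

The same argument applies to the GOE, with the same function $u$. Marking its quantities by the subscript $G$, we have
$$U(a)=(u*p_G)(a)+O(n^{-1+C\kappa})\qquad(|a|\le\varphi).\tag{15}$$

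Let $\Lambda=\sqrt{6/\kappa}$, and define $K$ by
$$\hat K(\xi)=\chi(\xi/\Lambda)\exp\big(i(\mu-\mu_G)\xi-(v-v_G)\xi^2/2+n^{-1/2}Q(\xi)\big).$$
This function has bounded support, and each of its derivatives is bounded uniformly in $n$. Hence $K$ has the required decay, and $\int K=\hat K(0)=1$.

We claim that $\hat p-\hat K\hat p_G=O(n^{-1+C\kappa})$. For $|\xi|\le\Lambda$ this follows directly from Lemma 16. For $\Lambda<|\xi|\le2/t$, both $\psi$ and $\psi_G$ are of this size, because $v,v_G\ge(\kappa/3)\log n$. For larger $|\xi|$ both sides vanish.

Fourier inversion gives $\|p-K*p_G\|_\infty=O(n^{-1+C\kappa})$. Both $p$ and $K*p_G$ have negligible $L^1$ norm outside $[-\varphi,\varphi]$, so the same bound holds in $L^1$. By (14) and (15),
$$\langle\Phi\rangle_t=V(0)=(U*K)(0)+O(n^{-1+C\kappa}).$$

Finally, if $E=0$ then $\omega=i\sqrt{1-t}$. Thus $\mu=\mu_G=0$ and $v-v_G=-(1-t)/\pi^2$, which gives the stated value of $\hat K(\pm\pi)$. ∎

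### 6.2 Proof of Lemma 16

In this proof, $\approx$ denotes equality up to $O(n^{-1+C\kappa})$, and for random quantities it is meant to hold w.o.p. Let $w=z+iy$ with $0\le y\le n^2$. Write
$$m=m(w),\qquad R=R(w)=(X-w)^{-1},\qquad Y=\operatorname{tr}R-nm,\qquad\Xi=e^{i\xi Z(X)}.$$

For a centred variable $x$ with cumulants $c_k$, the cumulant expansion reads
$$\mathrm E[xg(x)]=\sum_{k=1}^4\frac{c_{k+1}}{k!}\mathrm Eg^{(k)}(x)+O\big(\mathrm E|x|^6\,\|g^{(5)}\|_\infty\big).$$
We apply it to each term on the right of
$$\mathrm E[\Xi\,(n+w\operatorname{tr}R)]=\sum_{i,j}\mathrm E[X_{ij}\,\Xi R_{ij}].$$

Let $\partial_{ij}$ be the derivative in the entry $X_{ij}=X_{ji}$. We have $\partial_{ij}Z=\pi^{-1}(2-\delta_{ij})\operatorname{Im}R_{ij}(z)$. Hence $\partial_{ij}^k(\Xi R_{ij})$ is $\Xi$ times a polynomial in $\xi$ and in the $ii$, $jj$ and $ij$ entries of $R(w)$, $R(z)$ and $R(\bar z)$. If $i\ne j$, the number of off-diagonal factors in each monomial has the parity of $k+1$. All resolvents have norm $O(1/t)$, so the sum of the remainders is $\approx0$.

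By Theorem 3, the off-diagonal entries and the deviations of the diagonal entries from their limits are $O(n^{-1/2+3\kappa})$. By (1), the average of those deviations is $O(n^{-1+6\kappa})$. Consequently, in an average over $i$ or over $i,j$ of a product of diagonal entries, we may replace each entry by its limit, up to $\approx$.

*Terms with $k=1$.* These sum to the expectation of $\Xi$ times
$$\frac1n\Big[-(\operatorname{tr}R)^2-\operatorname{tr}R^2+\iota\sum_iR_{ii}^2\Big]+\frac{i\xi}{\pi n}\Big[2\operatorname{tr}(R\operatorname{Im}R(z))-\iota\sum_iR_{ii}\operatorname{Im}R_{ii}(z)\Big].$$
By (1),
$$\frac{(\operatorname{tr}R)^2}n\approx nm^2+2mY,\qquad\frac{\operatorname{tr}R^2}n\approx\frac{m^2}{1-m^2},\qquad\frac{\operatorname{tr}RR(z)}n\approx\frac{\omega m}{1-\omega m}.\tag{16}$$
The last relation also holds with $\bar z,\bar\omega$ in place of $z,\omega$.

*Terms with $k=2$.* These carry a factor $n^{-3/2}$. The monomials with three off-diagonal factors contribute $\approx0$.

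A monomial with one off-diagonal factor gives a sum $\alpha^{\mathsf T}R^\circ\beta$. Here $R^\circ$ is a resolvent with its diagonal deleted, and $\alpha,\beta$ are within Euclidean distance $n^{C\kappa}$ of bounded multiples of the all-ones vector $\mathbf 1$. By Theorem 3, $\mathbf 1^{\mathsf T}R^\circ\mathbf 1=O(n^{1/2+C\kappa})$. As $\|R^\circ\|=O(1/t)$, the same bound holds for $\alpha^{\mathsf T}R^\circ\beta$. These monomials therefore contribute $\approx0$ as well.

The terms $i=j$ contribute $\approx n^{-1/2}mQ_0(\xi,m)\psi$. Here $Q_0$ is a polynomial with bounded coefficients, of degree at most $2$ in $\xi$, and $Q_0=0$ for the GOE.

*Terms with $k=3$.* Only the monomials with $i\ne j$ and no off-diagonal factor matter. They come from $\Xi\,\partial_{ij}^3R_{ij}$ and $3\,\partial_{ij}^2\Xi\,\partial_{ij}R_{ij}$, and contribute
$$\approx s_4\Big(-m^4+\frac{i\xi}\pi m^2\operatorname{Im}(\omega^2)\Big)\psi.$$

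*Terms with $k=4$.* These carry a factor $n^{-5/2}$, and for $i\ne j$ each monomial contains an off-diagonal factor. They contribute $\approx0$.

Collecting terms and using $m^2+wm+1=0$, we obtain
$$(w+2m)\,\mathrm E[\Xi Y]\approx\Big(\mathcal A(m)+\frac{i\xi}\pi\mathcal B(m)+n^{-1/2}mQ_0(\xi,m)\Big)\psi,\tag{17}$$
where
$$\mathcal A(m)=-\frac{m^2}{1-m^2}+\iota m^2-s_4m^4,$$
$$\mathcal B(m)=\frac1i\Big(\frac{\omega m}{1-\omega m}-\frac{\bar\omega m}{1-\bar\omega m}\Big)-\iota m\operatorname{Im}\omega+s_4m^2\operatorname{Im}(\omega^2).$$

Now $Z=\pi^{-1}\operatorname{Im}\int_z^{z+i\infty}Y\,dw$. The range $y>n^2$ contributes $O(1/n)$ in mean. On the ray we have $|w+2m|=\Theta(1+y)$ and $dw/(w+2m)=-dm/m$. We integrate (17), together with its complex conjugate at $-\xi$. Direct computation, using $|\omega|^2=1-t$, gives
$$\frac1\pi\operatorname{Im}\int_0^\omega\mathcal A(m)\frac{dm}m=\mu,\qquad\frac1{\pi^2}\operatorname{Im}\int_0^\omega\mathcal B(m)\frac{dm}m=v.$$
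Hence, for a polynomial $Q$ as in the statement,
$$\psi'(\xi)=i\,\mathrm E[\Xi Z]\approx\big(i\mu-v\xi+n^{-1/2}Q'(\xi)\big)\psi(\xi).$$
We have $v>0$, and $n^{-1/2}Q(\xi)=o(1)$ for $|\xi|\le2/t$. Variation of constants therefore proves part 1.

For part 2, the expansion is exact and consists of the terms with $k=1$. By (1), each error in (16) is $O(n^\varepsilon/(nt\operatorname{Im}w))$. After integration along the ray, the differential equation holds for $|\xi|\le1$ with error $O(n^{2\varepsilon}/(nt))$, which is $o(1)$ for small $\varepsilon$. Since $v=\tau\sigma^2+O(1)$, part 2 follows. ∎

## 7 The Gaussian Ensemble

### 7.1 Proof of Proposition 11, part 1

The eigenvalues $x_1,\dots,x_n$ of $\sqrt nG$ have joint density $\mathcal Z_n^{-1}\prod_{i<j}|x_i-x_j|\prod_je^{-x_j^2/4}$. Let
$$S_n(x)=\mathrm E\prod_j\operatorname{sgn}(x-x_j),$$
so that $U(a)=(-1)^nS_n(\pi a/\sqrt n)$.

Let $\mathcal D_k(x)=\mathrm{He}_k(x)e^{-x^2/4}$, where $\mathrm{He}_k$ is the monic Hermite polynomial for the standard normal law. It is also the expected characteristic polynomial of the above ensemble in dimension $k$.

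Differentiating $S_n$ pins one eigenvalue at $x$. The remaining signs then cancel the absolute values $|x-x_j|$ in the density. Thus
$$S_n'=c_n\mathcal D_{n-1},\qquad c_n=\frac{2n\mathcal Z_{n-1}}{\mathcal Z_n}=\frac{2^{(1-n)/2}}{\Gamma(n/2)},\tag{18}$$
where the value of $c_n$ comes from Mehta's integral.

We have $c_{n+2}=c_n/n$ and $2\mathcal D_n'=n\mathcal D_{n-1}-\mathcal D_{n+1}$. Integrating (18) from $+\infty$ gives
$$S_n-S_{n+2}=\frac{2c_n}n\mathcal D_n,\qquad S_2(0)=1-\sqrt2.$$
Put $a_j=\binom{2j}j4^{-j}$. At $x=0$ and $n=2j$, the right side of the first identity equals $\sqrt2(-1)^ja_j$. The sequence $(a_j)$ is decreasing and convex, and $\sum_{j\ge0}(-1)^ja_j=2^{-1/2}$. Therefore
$$S_{2j}(0)=\sqrt2\sum_{i\ge j}(-1)^ia_i=\frac{(-1)^j}{\sqrt{2\pi j}}\,(1+O(1/j)).$$
For odd $n$, symmetry gives $S_n(0)=0$.

Let $s(a)=\sqrt{\pi n}\,S_n(\pi a/\sqrt n)$. By (18) and Stirling's formula,
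$$(s,s',s'')(0)=\begin{cases}(-1)^{n/2}\,(1,0,-\pi^2)+O(1/n)&n\text{ even},\\(-1)^{(n-1)/2}\,(0,\pi,0)&n\text{ odd}.\end{cases}$$
Up to $O(1/n)$, these are the initial data of $\cos(\pi(a-n/2))$.

The equation $\mathcal D_{n-1}''=-(n-\frac12-\frac{x^2}4)\mathcal D_{n-1}$ gives $s'''=-(\pi^2+O(1/n))s'$ for $|a|\le n^{1/4}$. By variation of constants,
$$s(a)=\cos\big(\pi(a-n/2)\big)+O\big((1+a^2)/n\big).$$
Multiplying by $(-1)^n(\pi n)^{-1/2}$ proves the assertion. ∎

### 7.2 Proof of Proposition 11, part 2

Moving $E$ to $\gamma_k$ replaces $a$ by $(1+o(1))(a-\bar k)+o(1)$. So we may assume that $E=\gamma_k$ and $\bar k=0$. Put $x_j=n\rho(\lambda_j-E)$. Then $\Gamma_k=x_{k+1}-x_k$ and
$$U(a)=\mathrm P[x_k<a\le x_{k+1}],\qquad\int U=\mathrm E\Gamma_k.$$
The ordered GOE eigenvalues have a log-concave density. By Prékopa's theorem, the function $U$ and the laws of the gaps are log-concave.

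By rigidity, the average of $\mathrm E\Gamma_j$ over $k\le j\le k+\sqrt n$ tends to $1$. Hence one of these gaps has mean at most $2$, and Theorem 6 shows that all of them are uniformly tight. Log-concavity then bounds their second moments. A second use of Theorem 6 shows that their means differ by $o(1)$. Thus
$$\mathrm E\Gamma_k\to1,\qquad\mathrm E\Gamma_k^2=O(1).$$
For fixed $\xi$ it follows that
$$\int U(a)e^{i\xi a/\sigma}da=\mathrm E[\Gamma_ke^{i\xi x_k/\sigma}]+o(1).\tag{19}$$

Fix $\tau\in(0,1)$ and apply Theorem 5 to the GOE with $t=n^{-\tau}$. For $j\in\{k,k+1\}$ it gives $x_j=y_j+Z+o(1)$ w.o.p., where $Z$ is independent of $(y_k,y_{k+1})$. Thus $\Gamma_k$ differs by $o(1)$ in $L^1$ from $\min(y_{k+1}-y_k,n)$, which is independent of $Z$. By Lemma 16, the right side of (19) equals
$$e^{-\tau\xi^2/2}\,\mathrm E[\Gamma_ke^{i\xi y_k/\sigma}]+o(1).$$

By Theorem 6, Lemma 16 and independence, $y_k/\sigma$ is asymptotically centred normal with variance $1-\tau$. The Cauchy–Schwarz inequality therefore gives
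$$\limsup_{n\to\infty}\big|\mathrm E[\Gamma_ke^{i\xi y_k/\sigma}]-1\big|=O(|\xi|\sqrt{1-\tau}).$$
Letting $\tau\to1$, we see that (19) tends to $e^{-\xi^2/2}$.

The log-concave densities $b\mapsto\sigma U(\sigma b)/\mathrm E\Gamma_k$ thus converge weakly to $\phi$. Weak convergence of log-concave densities to a continuous density is uniform, which proves the assertion. ∎

## 8 Conclusion

For even $n$, the sign of $\det A_n$ has a bias of order $n^{-1/2}$ whose direction is determined by $n$ modulo $4$. The constant is $\sqrt e$ times the GOE constant. The proof traces this factor to the diagonal. Reducing the diagonal variance from $2$ to $1$ lowers the variance of the common eigenvalue shift by $\pi^{-2}$, and parity tests that shift at frequency $\pi$.

The exponent $3/5$ arises only in Proposition 9, since all other errors are $O(n^{-1+\varepsilon})$. We do not know whether Theorem 1 holds with an error of the latter size. It would also be interesting to treat adjacency matrices of random graphs. Their zero diagonal and nonzero mean are not covered by Theorems 4 and 5 as stated here.

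## References

1. Aizenman, M., Peled, R., Schenker, J., Shamis, M., Sodin, S.: Matrix regularizing effects of Gaussian perturbations. Commun. Contemp. Math. **19** (2017)
2. Behrisch, M., Coja-Oghlan, A., Kang, M.: The order of the giant component of random hypergraphs. Random Structures and Algorithms **36** (2010)
3. Bloemendal, A., Erdős, L., Knowles, A., Yau, H.-T., Yin, J.: Isotropic local laws for sample covariance and generalized Wigner matrices. Electron. J. Probab. **19** (2014)
4. Bourgade, P.: Extreme gaps between eigenvalues of Wigner matrices. J. Eur. Math. Soc. **24** (2022); arXiv:1812.10376
5. Bourgade, P., Erdős, L., Yau, H.-T., Yin, J.: Fixed energy universality for generalized Wigner matrices. Comm. Pure Appl. Math. **69** (2016)
6. Bourgade, P., Lopatto, P., Zeitouni, O.: Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices. arXiv:2312.13335
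7. Bourgade, P., Mody, K.: Gaussian fluctuations of the determinant of Wigner matrices. Electron. J. Probab. **24** (2019)
8. Campos, M., Jenssen, M., Michelen, M., Sahasrabudhe, J.: The least singular value of a random symmetric matrix. Forum Math. Pi **12** (2024); arXiv:2203.06141
9. Chen, C.-F., Garza-Vargas, J., Tropp, J.A., van Handel, R.: A new approach to strong convergence. arXiv:2405.16026
10. Costello, K.P., Tao, T., Vu, V.: Random symmetric matrices are almost surely nonsingular. Duke Math. J. **135** (2006)
11. Delannay, R., Le Caër, G.: Distribution of the determinant of a random real-symmetric matrix from the Gaussian orthogonal ensemble. Phys. Rev. E **62** (2000)
12. Erdős, L., Péché, S., Ramírez, J.A., Schlein, B., Yau, H.-T.: Bulk universality for Wigner matrices. Comm. Pure Appl. Math. **63** (2010)
13. Erdős, L., Yau, H.-T.: Gap universality of generalized Wigner and β-ensembles. J. Eur. Math. Soc. **17** (2015)
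14. Erdős, L., Yau, H.-T., Yin, J.: Rigidity of eigenvalues of generalized Wigner matrices. Adv. Math. **229** (2012)
15. Forrester, P.J., Lebowitz, J.L.: Local central limit theorem for determinantal point processes. J. Stat. Phys. **157** (2014)
16. Gustavsson, J.: Gaussian fluctuations of eigenvalues in the GUE. Ann. Inst. H. Poincaré Probab. Statist. **41** (2005)
17. Landon, B., Lopatto, P., Sosoe, P.: Single eigenvalue fluctuations of general Wigner-type matrices. Probab. Theory Related Fields **188** (2024)
18. Landon, B., Sosoe, P.: Applications of mesoscopic CLTs in random matrix theory. Ann. Appl. Probab. **30** (2020)
19. Landon, B., Sosoe, P.: Almost-optimal bulk regularity conditions in the CLT for Wigner matrices. arXiv:2204.03419
20. Majumdar, S.N., Nadal, C., Scardicchio, A., Vivo, P.: Index distribution of Gaussian random matrices. Phys. Rev. Lett. **103** (2009)
21. The On-Line Encyclopedia of Integer Sequences, entry A118994
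22. OpenAI: The sharp exponential rate of singularity for symmetric Bernoulli matrices. Preprint (2026), github.com/openai/math
23. O'Rourke, S.: Gaussian fluctuations of eigenvalues in Wigner random matrices. J. Stat. Phys. **138** (2010)
24. Tao, T., Vu, V.: A central limit theorem for the determinant of a Wigner matrix. Adv. Math. **231** (2012)
25. Zhang, A.: Quantitative gap universality for Wigner matrices. arXiv:2507.20442
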